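\documentclass[12pt]{article}

\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand\A{{\mathbb A}}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\D{{\mathcal D}}
\newcommand\OO{{\mathcal O}}
\newcommand\EE{{\mathcal E}}
\newcommand\NN{{\mathcal N}}
\newcommand\YY{{\mathcal Y}}
\renewcommand\k{{\bf k}}
\newcommand\Olog{\Omega^1_{\log}}

\newtheorem{lmm}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\def\Ext{\operatorname{Ext}}
\def\End{\operatorname{End}}
\def\Sp{\operatorname{Sp}}
\def\Fr{\operatorname{Fr}}
\def\Mat{\operatorname{Mat}}
\def\Aut{\operatorname{Aut}}
\def\Mor{\operatorname{Mor}}
\def\Pic{\operatorname{Pic}}
\def\Symp{\operatorname{Symp}}
\def\Sym{\operatorname{Sym}}
\def\gr{\operatorname{gr}}
\def\MS{\operatorname{SS}}

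\title{Morita equivalences of algebras\\ of differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We prove that the algebras of differential operators on two smooth complex affine
varieties with even canonical classes are Morita equivalent if and only if the cotangent
bundles are isomorphic as symplectic varieties. More precisely, Morita equivalences modulo
local systems of rank one correspond bijectively to symplectomorphisms modulo shifts by
logarithmic $1$-forms. The correspondence is defined by reduction to positive
characteristic, and its inverse is constructed by means of microlocal sheaf theory.

\section{Introduction}

The aim of this paper is to prove the following statement.

\begin{thm}\label{thm:iff}
Let $X$ and $Y$ be smooth connected affine spin varieties over $\C$. The algebras of
differential operators $\D(X)$ and $\D(Y)$ are Morita equivalent over $\C$ if and only if
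there is an algebraic symplectomorphism
$$T^*X\simeq T^*Y\,\,.$$
\end{thm}

We call $X$ {\it spin} if the class $w_2(X)\in H^2(X(\C),\Z/2\Z)$, which is the canonical
class modulo $2$, vanishes. Curves, complete intersections in an affine space, linear
algebraic groups, and open subsets of these, are all spin.

In fact we describe all Morita equivalences. Denote by $\Mor(X,Y)$ the set of isomorphism
classes of invertible $\D(Y)$-$\D(X)$-bimodules over $\C$, and by $\Symp(X,Y)$ the set of
algebraic symplectomorphisms $T^*X\to T^*Y$. The group $H^1(X,\C^\times)$ of flat line
bundles with regular singularities acts on the first set by tensor product. A closed
$1$-form $\beta$ on $X$ defines the shift
$$T_\beta\in \Symp(X,X),\qquad T_\beta(x,\xi)=(x,\xi+\beta(x))\,\,.$$
So the finite-dimensional space $\Olog(X)$ of regular $1$-forms with logarithmic poles at
infinity acts on the second set. The group of logarithmic shifts depends only on the
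symplectic variety $T^*X$, because $\Olog(X)=\Olog(T^*X)$ and $T_\beta$ is the flow of the
vector field dual to $\beta$.

\begin{thm}\label{thm:main}
For $X,Y$ as in Theorem \ref{thm:iff}, reduction to positive characteristic gives a
canonical bijection
$$\Mor(X,Y)\big/H^1(X,\C^\times)\;\simeq\;\Symp(X,Y)\big/\Olog(X)$$
compatible with compositions. In particular, the group $\Pic\D(X)$ of Morita
autoequivalences fits into an exact sequence
$$1\to H^1(X,\C^\times)\to \Pic\D(X)\to \Symp(X,X)\big/\Olog(X)\to 1\,\,.$$
\end{thm}

Belov-Kanel and Kontsevich \cite{BK} conjectured that the automorphisms of the Weyl
algebra $A_n=\D(\A^n)$, and also its Morita autoequivalences, correspond to polynomial
symplectomorphisms. In Section 9 of their paper they asked about other varieties, and
observed that the naive extension fails for the automorphism
$\partial\mapsto\partial+c/x$ of $\D(\A^1\setminus\{0\})$. Theorem \ref{thm:main} answers
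their question in its Morita form: for spin varieties, logarithmic terms of this kind are
the only discrepancy between the two sides.

The difficult direction is the construction of a bimodule from a symplectomorphism. For
$X=Y=\A^n$ Dodd \cite{Dodd} deduced it from a general statement on the quantization of
smooth Lagrangian subvarieties. Kanel-Belov and Fedorov \cite{KF} have since found
counterexamples to that statement, and to the conjecture of Kontsevich \cite{Ko} behind it.
One of them is the graph of a noninvertible symplectic endomorphism of $\A^4$, so
smoothness and topology of the graph cannot suffice. A proof of the conjecture on
$\Aut(A_n)$ by tame approximation was announced in \cite{KEY}. We use neither
\cite{Dodd} nor \cite{KEY}.

The idea is the following. A sheaf whose microsupport is the graph of $\phi$ exists in a
thin neighborhood of any compact part of the graph, for soft reasons. If $\phi$ is
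invertible, we can transport the dilations of $T^*X$ by $\phi$, and use them to inflate such
a neighborhood until it contains a prescribed compact set. The graph is algebraic, so one
large compact set is enough, and the Riemann--Hilbert correspondence produces a
$\D$-module (Section \ref{sec:sheaves}). Its support modulo $p$ is a priori only a
deformation of the graph. We show that this deformation is logarithmic, and that
logarithmic deformations stay at a bounded distance from their origin (Section
\ref{sec:log}). This forces the support to be a graph again (Section \ref{sec:proof}).

\subsection{First examples}

If $X$ is a curve other than $\A^1$, every symplectomorphism of $T^*X$ preserves the
fibration, and Theorem \ref{thm:main} agrees with the known description of $\Pic\D(X)$, see
\cite{CH,BW}. For $X=\A^1$ it agrees with Stafford's theorem $\Pic A_1=\Aut A_1$ \cite{St}.

If $X$ is spin and $H_1(X(\C),\Z)=0$, both correction terms vanish and
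$$\Pic\D(X)\simeq \Symp(X,X)\,\,.$$
This applies to every simply connected semisimple group. For $X=\A^n$ it is Conjecture 6 of
\cite{BK}.

\section{Differential operators in finite characteristic}

From now on $X$ and $Y$ are smooth connected affine varieties, not necessarily spin. We write
$\theta=\sum\xi_i\,dx_i$ and $\omega=d\theta$ for the canonical forms on a cotangent bundle.
The methods of this section go back to \cite{Ts,BK}; compare also \cite{Ti}.

\subsection{Infinite primes}

By an {\it infinite prime} we mean an isomorphism $\iota$ between $\C$ and an ultraproduct
of a sequence of fields $\k_i=\overline{\mathbb F}_{p_i}$. A finitely presented object over
$\C$ has a model over a finitely generated ring $R\subset \C$ smooth over $\Z$, and $\iota$
gives homomorphisms $R\to\k_i$ for almost all $i$ in the sense of the ultrafilter. We denote
reductions by the subscript $\k$, and all statements about them are meant for almost all
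$i$. Conversely, a sequence of polynomials of bounded degree over the fields $\k_i$ has a
limit, which is a complex polynomial. The Frobenius maps give a nontrivial automorphism $\Fr$
of $\C$.

We often use generic freeness. If an $R$-algebra has a nonnegative filtration whose
associated graded algebra is commutative and finitely generated, then any finitely generated
module over it becomes $R$-free after inverting a nonzero element of $R$. In particular, such a
module vanishes over $\C$ if its reductions vanish.

By \cite{BMR}, the algebra $\D(X)_\k$ is an Azumaya algebra of degree $p^{\dim X}$ over its
center. The formulas
$$u\mapsto u^p,\qquad v\mapsto v^p-v^{[p]}$$
for functions $u$ and vector fields $v$ define a Frobenius-linear isomorphism from
$\OO(T^*X_\k)$ onto the center. We use it to regard $\D(X)_\k$-modules as sheaves on
$T^*X_\k$, so Frobenius twists do not appear in the notation.

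\subsection{The symplectomorphism attached to a bimodule}

An invertible bimodule identifies the centers of the two algebras.

\begin{prop}\label{prop:symbol}
For $M\in\Mor(X,Y)$ the isomorphisms $T^*X_\k\to T^*Y_\k$ defined by $M_\k$ are symplectic.
They and their inverses have bounded degree, so they have a limit
$\phi_{M,\iota}\in\Symp(X,Y)$.
\end{prop}

{\bf Proof}: We have $\D(Y)\simeq e\Mat_r(\D(X))e$, where the entries of the idempotent $e$
generate the unit two-sided ideal. A central element $z\in\D(X)_\k$ corresponds to $ze$.

Choose generators $y_j$ of $\OO(Y)$ and vector fields $v_j$ such that $v=\sum v(y_j)v_j$ for
every vector field $v$. The center of $\D(Y)_\k$ is generated by the elements $y_j^p$ and
$v_j^p-\sum_l v_j^p(y_l)v_l$, which are linear combinations of words of length $O(p)$ in the
$y_j,v_j$. Fix a compactification of $X$ with normal crossing boundary. The corresponding
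elements $z$ have order at most $Cp$, and when they are written in logarithmic vector fields
their coefficients have poles of order at most $Cp$, where $C$ is independent of $p$. Near a
general point of a boundary component $x_1=0$ write
$$z=\sum_\alpha c_\alpha^p\,\big((x_1\partial_1)^p-x_1\partial_1\big)^{\alpha_1}
\partial_2^{p\alpha_2}\cdots\partial_n^{p\alpha_n}\,\,.$$
We see that $|\alpha|\le C$ and that $c_\alpha$ has a pole of order at most $C$. So the
functions on $T^*X_\k$ in question lie in the reduction of a fixed finite-dimensional space.
The same holds for the inverse bimodule.

Lift $R\to\k$ to the Witt vectors $W_2(\k)$. By \cite[Lemma 2]{BK}, applied in \'etale
coordinates, the Poisson bracket of central elements $z_1,z_2$ equals
$-[\tilde z_1,\tilde z_2]/p$ for arbitrary lifts $\tilde z_1,\tilde z_2$. The elements
$e\tilde z_i(1-e)$ and $(1-e)\tilde z_ie$ are divisible by $p$. Hence
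$[e\tilde z_1e,e\tilde z_2e]=e[\tilde z_1,\tilde z_2]e$, and the bracket is preserved. $\Box$

\medskip

Clearly $\phi_{M'\otimes M,\iota}=\phi_{M',\iota}\circ\phi_{M,\iota}$.

\subsection{Flat line bundles}

A flat line bundle $\EE$ on $X$ gives an invertible bimodule
$M(\EE)=\EE\otimes_{\OO(X)}\D(X)$.

\begin{lmm}\label{lmm:flat}
{\rm (a)} We have $\phi_{M(\EE),\iota}=T_\beta$ for a $1$-form $\beta$, which is logarithmic
if and only if $\EE$ has regular singularities. If $\EE=(\OO,d+\alpha)$, then
$\beta-\alpha\in\Olog(X)$.

{\rm (b)} If $M\in\Mor(X,X)$ and $\phi_{M,\iota}$ is a shift, then $M\simeq M(\EE)$ for some
$\EE$.
\end{lmm}

{\bf Proof}: (a) The map of centers is the shift by the $p$-curvature, which is additive in
$\EE$. At the generic point of a boundary component the connection form can be written as
$dg+\alpha_0$, with $g$ rational and $\alpha_0$ logarithmic. The $p$-curvature of $d+dg$ is
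$dg$, as in \cite[Proposition 3]{BK}. That of $d+\alpha_0$ is logarithmic, because
logarithmic vector fields are stable under $v\mapsto v^{[p]}$. So along every boundary
component $\beta$ differs from the connection form by a logarithmic form.

(b) For $u\in\OO(X)$ the operator $u\otimes1-1\otimes u$ has zero $p$-th power on $M_\k$.
Apply generic freeness to the graded module of $M$ for the order filtration. It shows that
$M$ is supported on the diagonal of $X\times X$. By Kashiwara's theorem
$M=\EE\otimes_{\OO(X)}\D(X)$ for a $\D(X)$-module $\EE$. As $M$ is finitely generated on the
right, $\EE$ is finitely generated over $\OO(X)$, hence is a vector bundle. The same applies to
the inverse bimodule, and the product of the two ranks is $1$. $\Box$

\subsection{The existence theorem}

The rest of the paper is mostly devoted to the next result.

\begin{thm}\label{thm:exist}
Let $\phi\in\Symp(X,Y)$ satisfy $\phi^*w_2(Y)=w_2(X)$. There exists $M\in\Mor(X,Y)$ such
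that for every infinite prime $\iota$
$$\phi_{M,\iota}=\phi\circ T_\beta\quad\mbox{ for some }\beta=\beta(\iota)\in\Olog(X)\,\,.$$
\end{thm}

It implies Theorems \ref{thm:iff} and \ref{thm:main}. Indeed, let $X,Y$ be spin and fix
$\iota$. The map sending $M$ to the class of $\phi_{M,\iota}$ modulo $\Olog(X)$ is surjective
by Theorem \ref{thm:exist}. Its fibers are the orbits of $H^1(X,\C^\times)$, by Lemma
\ref{lmm:flat} applied to $M^{-1}\otimes M'$. Every orbit contains a bimodule given by Theorem
\ref{thm:exist}, so the map does not depend on $\iota$.

In proving Theorem \ref{thm:exist} we may assume that $\phi$ is {\it exact}, i.e. that
$\phi^*\theta-\theta$ is an exact form. Indeed, in general $\phi^*\theta-\theta=\alpha+dh$
with $\alpha$ a closed form on $X$. Then $\phi\circ T_{-\alpha}$ is exact, and $T_\alpha$ is
covered by Lemma \ref{lmm:flat}(a).

\section{Sheaves with prescribed microsupport}\label{sec:sheaves}

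\subsection{Two facts from microlocal sheaf theory}

A {\it sheaf} on a real manifold $Q$ will mean a bounded complex of sheaves of complex vector
spaces. We regard the microsupport $\MS(F)$, with the zero section removed, as a subset of
the cosphere bundle $S^*Q$. Where $\MS(F)$ is a Legendrian submanifold, $F$ is called
{\it simple} if its microlocal stalk has total dimension one. Our reference for these notions
is \cite{KS}. We need two further results.

\medskip

{\bf (I)} {\it Let $\psi$ be the endpoint of a compactly supported contact isotopy of $S^*Q$.
For every sheaf $F$ there is a sheaf $F'$ with $\MS(F')=\psi(\MS(F))$, which is simple at
$\psi(q)$ whenever $F$ is simple at $q$.}

This is the theorem of Guillermou, Kashiwara and Schapira \cite{GKS}. Simplicity is preserved
by \cite[\S7.5]{KS}.

\medskip

{\bf (II)} {\it Let $\Gamma\subset S^*Q$ be a compact Legendrian submanifold without boundary,
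with $Q$ and $\Gamma$ orientable. Assume that the Maslov class of $\Gamma$ vanishes and that
$w_2(\Gamma)$ is the pullback of $w_2(Q)$. Then there is a sheaf $F$, simple along $\Gamma$,
such that $\MS(F)=\Gamma\sqcup\Gamma'$ for another compact Legendrian submanifold $\Gamma'$.}

This is Guillermou's doubling construction; $\Gamma'$ is a small Reeb translate of $\Gamma$.
The hypotheses give a simple microlocal sheaf on $\Gamma$ by \cite[Part 10]{Gu}. Its doubling
is constructed in \cite[Parts 11, 12]{Gu} for spaces of $1$-jets, and in \cite{NS,KL} for all
cosphere bundles. Genericity or analyticity assumptions on $\Gamma$ are harmless by (I).

\subsection{Inflating a thin neighborhood}

For a smooth complex variety $Z$ put $J(Z)=T^*Z\times\C\times S^1$. We identify it with the
open part $\{\tau\ne0\}$ of $S^*(Z\times\C)$, where $\tau$ is dual to the coordinate $t$ on
$\C$, by sending $(x,\xi,t,u)$ to the ray of the covector
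$${\rm Re}\,\big(u\,(dt+\theta)\big)\,\,.$$
The use of such an extra variable is borrowed from \cite{PS,Ta}. Let $L\subset T^*Z$ be a
smooth closed connected Lagrangian subvariety with $\theta|_L=df$ for a regular function $f$. It
defines the Legendrian submanifold
$$\Lambda_L=\{(l,-f(l),u)\,|\,\,l\in L,\ u\in S^1\}\subset J(Z)\,\,.$$
We call $L$ {\it realizable} if for every compact set $B\subset J(Z)$ there is a sheaf on
$Z\times\C$ which, in some neighborhood of $B$, has microsupport $\Lambda_L$ and is simple.

\begin{prop}\label{prop:real}
Let $\phi\in\Symp(X,Y)$ be exact, with $\phi^*w_2(Y)=w_2(X)$. Then
$$L=\{(x,-\xi;\phi(x,\xi))\}\subset T^*Z,\qquad Z=X\times Y\,,$$
is realizable.
\end{prop}

{\bf Proof}: The exact symplectomorphism ${\rm id}\times\phi$ lifts to a contact isomorphism
$J(X\times X)\simeq J(Z)$. It identifies $\Lambda=\Lambda_L$ with the lift, at $t=0$, of the
conormal bundle of the diagonal. Transport to $J(Z)$ the maps
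$$\rho_r(x,\xi,t,u)=(x,r\xi,rt,u),\qquad 0\le r\le1\,,$$
of $J(X\times X)$. For $r>0$ they are contact transformations preserving $\Lambda$, and
$\rho_0$ is a retraction onto a Legendrian submanifold $O$. Let $B$ be compact and put
$A=\rho_0(B)$.

We first construct a sheaf which has the required properties near $A$. Identify a
neighborhood of $\Lambda$ with a neighborhood of the zero section in the space of $1$-jets of
functions on $\Lambda$. Choose a smooth function $g$ on $\Lambda$ such that $g=1$ near
$A\cap\Lambda$, the set $\{g\ge0\}$ is compact, and $0$ is a regular value. For small
$\epsilon>0$ the generating function
$$\epsilon\,(y^3-3gy+2),\qquad y\in\R\,,$$
embeds the compact hypersurface $\Gamma=\{y^2=g\}\subset\Lambda\times\R$ into $J(Z)$ as a
Legendrian submanifold. Near $A\cap\Lambda$ it coincides with $\Lambda$.

The Stiefel--Whitney classes of $\Gamma$ are pulled back from $\Lambda$. So is its Maslov class,
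because $\Gamma$ has a generating function. The cone over $\Lambda$ is a complex Lagrangian
submanifold, and the complex Lagrangian Grassmannian is simply connected, so this Maslov class
is zero. Further, $\Lambda\simeq T^*X\times S^1$ has $w_2=0$, while $w_2(Z\times\C)$ restricts
to $w_2(X)+\phi^*w_2(Y)=0$. So (II) gives a sheaf $F$ with $\MS(F)=\Gamma\sqcup\Gamma'$.

The set $A\cap\MS(F)$ is the disjoint union of $A\cap\Lambda$ and another compact set $A'$.
Since $\dim O+\dim\MS(F)<\dim J(Z)$, a small generic contact isotopy supported near $A'$, and
away from $\Lambda$, removes the latter intersections. By (I) we may therefore assume that $F$
has microsupport $\Lambda$ and is simple in a neighborhood $U$ of $A$.

For some $r>0$ we have $\rho_r(B)\subset U$. Cutting off the contact Hamiltonian of the family
$\rho$, we get a compactly supported isotopy whose endpoint $\psi$ equals $\rho_r$ near $B$.
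Apply (I) to $\psi^{-1}$ and $F$. Near $B$ the new sheaf is simple, with microsupport
$\rho_r^{-1}(\Lambda)=\Lambda$. $\Box$

\medskip

We now pass to the symplectic vector space $V=T^*\A^N$. For a closed embedding
$i:Z\subset\A^N$ denote by $L^\sharp\subset V$ the preimage of $L$ under the restriction map
$V|_Z\to T^*Z$.

\begin{lmm}\label{lmm:linear}
{\rm (a)} If $L$ is realizable, then so is $gL^\sharp$ for every $g\in\Sp(V)$.

{\rm (b)} For any closed subvariety $S\subset V$ of dimension $N$ and a general $g\in\Sp(V)$,
the projection $gS\to\A^N$ is finite.
\end{lmm}

{\bf Proof}: (a) For $g=1$ take the direct image under $Z\times\C\subset\A^N\times\C$. The
connected group $\Sp(V)$ acts on $J(\A^N)$ by contact transformations. So on any compact set
$g$ agrees with the endpoint of a compactly supported isotopy, and (I) applies.

(b) The group $\Sp(V)$ is transitive on the hyperplane at infinity $\PP^{2N-1}$. The points at
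infinity of $S$ and of $\{x=0\}$ form two subvarieties of dimension $N-1$, which become
disjoint after a general translation. $\Box$

\subsection{From one compact set to an algebraic $\D$-module}

\begin{prop}\label{prop:rh}
Let $L\subset V$ be realizable and finite over $\A^N$. Then there is a regular holonomic
algebraic $\D$-module $\NN$ on $\A^N\times\A^1$ whose characteristic cycle, outside the zero
section, is the cone over $\Lambda_L$ with multiplicity one.
\end{prop}

{\bf Proof}: {\bf Step 1: a cut-off kernel}. Write covectors on $\C^N\times\C$ as
$(\zeta,\tau)$, so that $\zeta=\tau\xi$. For $c>0$ consider
$$C=\{(x,\rho)\in\C^N\times\R\,|\,\,c|x|\le\rho<c\},\qquad
W=\{(x,t)\,|\,\,c|x|\le|t|<c\}\,\,.$$
Let $K$ be the direct image of the constant sheaf $\C_{C\times S^1}$ under the map
$(x,\rho,u)\mapsto(x,\rho u)$. It has compact support. The map $C\times S^1\to W$ only collapses a
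circle to the origin, so there is a distinguished triangle
\begin{equation}\label{eq:tr}
\C_W\to K\to \C_{\{0\}}[-1]\to\,\,.
\end{equation}
All covectors $(\zeta,\sigma)$ in the microsupport of $\C_C$ satisfy $|\zeta|\le c\sigma$. By
the estimate for proper direct images,
\begin{equation}\label{eq:K}
\MS(K)\subset\{|\zeta|\le c|\tau|\}\,\,.
\end{equation}
We claim also that
\begin{equation}\label{eq:W}
\MS(\C_W)\cap\{|\zeta|<c|\tau|\}\subset\{|t|=c\}\,\,.
\end{equation}
This needs a check only at the origin. There we may replace $W$ by the cone
$\{c|x|\le|t|\}$, and the fiber of the microsupport is the support of the Fourier--Sato transform
\cite[Theorem 5.5.5]{KS}. The stalk of this transform at $(\zeta,\tau)$ is the cohomology with
compact supports of
$$\{(x,t)\,|\,\,c|x|\le|t|,\ {\rm Re}(\zeta x+\tau t)\le0\}\,\,.$$
For $|\zeta|<c|\tau|$ this set maps properly, with convex fibers, onto a closed sector of
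angle less than $2\pi$ in the $t$-plane. So the cohomology vanishes, which proves (\ref{eq:W}).

\medskip

{\bf Step 2: a sheaf on a large ball}. Fix $r>0$. As $L$ is finite over $\A^N$, we can choose
$c>2r$ such that $|\xi|<c$ and $|f|<c/2$ on the part of $L$ where $|x|\le r+1$. Let $G$ be a
sheaf realizing $\Lambda_L$ near the compact set
$$B=\{|x|\le r+1,\ |\xi|\le c,\ |t|\le 2c\}\,\,.$$
Consider the additive convolution $F=G*K$ over the region $\{|x|<r,\ |t|<c/2\}$.

A covector in the microsupport of a convolution at a point $z$ belongs to the microsupports
of the two factors at points $z',z''$ with $z=z'+z''$. For $F$ it follows from (\ref{eq:K})
that the covector at $z'$ lies in $B$, hence in $\Lambda_L$. So $\MS(F)$ is contained in the
open set $\Omega=\{|\zeta|<c|\tau|\}$. A covector in $\MS(G*\C_W)\cap\Omega$ would in the same
way have $|t'|<c/2$, and $|t''|=c$ by (\ref{eq:W}). This contradicts $|t'+t''|<c/2$. By
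(\ref{eq:tr}), $F$ is microlocally isomorphic to $G[-1]$ on $\Omega$. We conclude that over the
ball of radius $r$ the sheaf $F$ is simple and its entire microsupport is $\Lambda_L$.

\medskip

{\bf Step 3: algebraization}. Choose an algebraic Whitney stratification of $\C^{N+1}$ with
connected strata, whose conormal bundles contain $\Lambda_L$. The cohomology of $F$ is
locally constant on the strata \cite[Proposition 8.4.1]{KS}. The function $|z|^2$ has finitely
many stratified critical values. So for large $r$, by Thom's isotopy lemma, $F$ extends to a
sheaf on $\C^{N+1}$ with the same property. Every stratum meets the ball, so the extension is
again simple with microsupport $\Lambda_L$.

Replace $F$ by the cone of the natural map from the constant sheaf with stalk $R\Gamma(F)$. By
Morse theory for the distance from a general point, the stalk at that point is now a finite
extension of microlocal stalks, hence is finite-dimensional. The stalk on any stratum differs
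from the cohomology of the complex link by a microlocal stalk. So all stalks are
finite-dimensional, by induction on the codimension. Exactly one perverse cohomology sheaf of
$F$ has $\Lambda_L$ in its microsupport, and the multiplicity is one. Let $\NN$ be the
module attached to it by the Riemann--Hilbert correspondence. $\Box$

\section{Logarithmic families}\label{sec:log}

\subsection{Logarithmic families do not escape}

A rational $1$-form on an irreducible variety is {\it logarithmic} if it belongs to
$\Olog(U)$ for some smooth dense open set $U$. Such forms are closed \cite{De}, have at most
logarithmic poles along every divisor of every smooth model, and are preserved by dominant
pullbacks and by traces.

Let $H$ be the coordinate on $\A^1$. We call a closed irreducible subvariety
$\Sigma\subset V\times\A^1$ of dimension $N+1$ a {\it logarithmic family} if
$$\omega|_\Sigma=dH\wedge\lambda$$
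for a logarithmic form $\lambda$ on $\Sigma$. We write $\Sigma_c\subset V$ for the fiber
$H=c$. This is a variant of a notion of Kontsevich \cite[\S4.1]{Ko}; we require $\lambda$ to be
logarithmic on the total space, and not only on the fibers.

Below, an {\it arc} is a point whose coordinates are algebraic Puiseux series in $s$, and
{\it bounded} means having no pole at $s=0$.

\begin{lmm}\label{lmm:escape}
Let $\Sigma$ be a logarithmic family.

{\rm (a)} The function $H$ is not constant on $\Sigma$, and $\Sigma_0$ is not empty.

{\rm (b)} Let $a(s)$ be an arc in the affine symplectic group of $V$. Suppose that there is an
arc $(v(s),H(s))$ in $\Sigma$ such that $a(s)v(s)$ and $H(s)$ are bounded. Then there is an arc
$l(s)$ in $\Sigma_0$ such that $a(s)l(s)$ is bounded.
\end{lmm}

{\bf Proof}: (a) If $H$ were constant, $\Sigma$ would be an isotropic subvariety of $V$ of
dimension $N+1$. Applying Lemma \ref{lmm:linear}(b) to a nonempty fiber, we choose linear
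symplectic coordinates such that $(x,H):\Sigma\to\A^{N+1}$ is dominant. On a suitable smooth
complete model of $\Sigma$ there is a divisor dominating $\{H=0\}$. Near its general point we
have analytic coordinates $(x,u)$ with $H=u^e$, and $\lambda=\sum\lambda_i\,dx_i+\lambda_0\,du/u$
with holomorphic coefficients. Comparing the coefficients of $dH\wedge dx_i$ we find
$$\partial\xi_i/\partial H=\lambda_i\,\,.$$
So the $\xi_i$ have no poles at $u=0$, and this point maps to $\Sigma_0$.

(b) We may regard the given arcs as maps from $T\setminus\{0\}$, where $T$ is a smooth curve
on which the function $s$ vanishes only at the point $0$. Let $\YY$ be the closure of
$$\{(a(s)v,H,s)\,|\,\,(v,H)\in\Sigma\}\quad\mbox{ in }\quad V\times\A^1\times T\,\,.$$
It is irreducible of dimension $N+2$. Its special fiber, over $0\in T$, is nonempty by
assumption.

We claim that every component $\Sigma'$ of the special fiber is a logarithmic family. It has
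dimension $N+1$, so on a suitable smooth complete model of $\YY$ there is a smooth divisor
$\Xi$ generically finite over $\Sigma'$. The variety $\YY$ is birational to $\Sigma\times T$,
so $\lambda$ defines a logarithmic form on it. Its residue along $\Xi$ is a constant.
Subtracting a multiple of $ds/s$ we get a form $\lambda'$ without a pole along $\Xi$, and
$\lambda'|_\Xi$ is logarithmic. Since $a(s)$ preserves $\omega$, on $\YY$ we have
$$\frac{ds}{s}\wedge(\omega-dH\wedge\lambda')=0\,\,.$$
Taking the residue along $\Xi$ gives $\omega|_\Xi=dH\wedge\lambda'|_\Xi$, and taking the trace
to $\Sigma'$ proves the claim.

By (a), the divisor $\{H=0\}$ in $\YY$ meets the special fiber and has no component
inside it. So it contains a curve which meets the special fiber and dominates $T$. This curve
gives the arc $l(s)$. $\Box$

\subsection{The support of a regular module modulo $p$}

\begin{prop}\label{prop:supp}
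Let $L\subset V$ be realizable and finite of degree $m$ over $\A^N$.There is an $A_N$-module $M$, locally free of rank $m$ over $\OO(\A^N)$, with the following
property. For every infinite prime there is a logarithmic family $\Sigma$, finite of degree $m$
over $\A^N\times\A^1$, such that $\Sigma_0=L$ with multiplicity one and the support of $M_\k$ is
the reduction of $\Sigma_1$.
\end{prop}

{\bf Proof}: Take $\NN$ from Proposition \ref{prop:rh} and put $\hbar=\partial_t^{-1}$, so that
$[t,\hbar]=\hbar^2$.

\medskip

{\bf Step 1: a lattice} (compare the Brieskorn lattices of \cite{DS}). The singular locus $S$
of $\NN$ is finite over $\A^N$, hence is closed in $\A^N\times\PP^1$ and disjoint from the
divisor $D=\{t=\infty\}$. Choose a good filtration $F_j$ of $\NN$ with $F_0=\NN$ outside $S$. By
regularity $\NN$ has a logarithmic lattice along $D$. We use this one lattice to extend all
$F_j$, $j\ge0$, to coherent sheaves on $\A^N\times\PP^1$.

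On the characteristic variety $\tau$ vanishes only along the zero section. So $\gr\NN$ is
finite over $\C[x,t,\tau]$, and we can fix $j\ge1$ such that $F_j$ generates $\NN$ and
$\tau\gr_j\NN=\gr_{j+1}\NN$. For large $\ell$ the finite $\C[x]$-module
$G=\Gamma(F_j(\ell D))$ generates $\NN$ and surjects onto $\gr_j\NN$, by Serre's theorems.
Therefore
$$\partial_iG+\partial_t\,tG\;\subset\;\Gamma(F_{j+1}(\ell D))=G+\partial_tG\,\,.$$
It follows that the finite $\C[x,\hbar]$-module
$$E=\C[\hbar]\,G\subset\NN[\partial_t^{-1}]$$
is stable under $t$ and $\hbar\partial_i$, and that $E[\hbar^{-1}]=\NN[\partial_t^{-1}]$.

The last module is coherent on $\A^N\times(\A^1\setminus\{0\})$ and has a flat connection, so
it is locally free. In particular $E$ is torsion-free. The submodules $\hbar^{-j}E$ form a good
filtration, which computes the characteristic cycle of $\NN$ on $\{\tau\ne0\}$. Thus
$E/\hbar E$, as a module over $\C[x,\xi,t]$, is supported on $\{(l,-f(l))\,|\,l\in L\}$ with
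multiplicity one. Hence $E$ has rank $m$. We put
$$M=E/(\hbar-1)E\,\,.$$

{\bf Step 2: the family}. The $p$-th powers of $x_i,\ \hbar\partial_i,\ t,\ \hbar$ are central
modulo $p$. They make $E_\k$ a coherent sheaf on the affine space with coordinates
$(x,\xi,t,H)$. By generic freeness $E_\k$ is torsion-free over $\k[x,\hbar]$. So every component
of its support is finite and surjective over the space of $(x,H)$, and the total degree is at
most $m$.

The support is cut out by the characteristic polynomials of linear combinations of the
$\k[x,\hbar]$-linear operators $(\hbar\partial_i)^p$ and $t^p$. These operators are
horizontal, so the coefficients of the characteristic polynomials lie in $\k[x^p,\hbar^p]$. On
a fixed set of generators of $E$ the operators act by matrices with entries of degree $O(p)$.
So the coefficients have bounded degree in $x^p,\hbar^p$ (compare \cite{Bi}).

The supports therefore have a limit $\widetilde\Sigma$ over $\C$. Let $\Sigma$ be its image in
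$V\times\A^1$, obtained by forgetting $t$. As $\hbar^p-1=(\hbar-1)^p$, the support of $M_\k$
is the reduction of $\Sigma_1$. In the same way, $\Sigma_0=L$ as a set. Every component of
$\Sigma$ contains $L$, and so has degree at least $m$ over $\A^N\times\A^1$. Hence $\Sigma$
is irreducible of degree $m$, the fiber $\Sigma_0$ has multiplicity one, and
$\widetilde\Sigma\to\Sigma$ is birational.

\medskip

{\bf Step 3: the form}. Put $\tau=1/H$. Then $\widetilde\Sigma\cap\{H\ne0\}$ is the limit of
the supports of $\NN_\k$ in the part $\{\tau\ne0\}$ of $T^*\A^{N+1}$. The Liouville form of
that space restricts to
$$\lambda=(dt+\theta)/H\,\,.$$
It suffices to prove that $\lambda$ is logarithmic. Indeed, then $\lambda$ is closed and
$\omega=d(H\lambda)=dH\wedge\lambda$.

Assume first that $(x,t):\widetilde\Sigma\to\A^{N+1}$ is dominant. On a dense open set
$U\subset\A^{N+1}$ the module $\NN$ is a flat bundle, of some rank $n$. By regularity it
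extends to a logarithmic connection on a normal crossing compactification $\overline U$. For a
logarithmic vector field $v$, the operator $v^p-v^{[p]}$ preserves this extension and is
horizontal. So the coefficients of the characteristic polynomial of the $p$-curvature are
sections of $\Sym^j\Omega^1(\log)$ on $\overline U_\k$. These spaces of sections are
reductions of finite-dimensional complex spaces. Passing to the limit we obtain on
$\widetilde\Sigma$ an identity of symmetric differentials
$$\lambda^n+s_1\lambda^{n-1}+\dots+s_n=0,\qquad
s_j\in\Gamma\big(\overline U,\Sym^j\Omega^1(\log)\big)\,\,.$$
On a suitable normal crossing model of $\widetilde\Sigma$ this says that $\lambda$ is integral
over the normal sheaf of rings $\Sym\Omega^1(\log)$. So $\lambda$ is logarithmic.

Assume now that $t$ is algebraic over $\C(x)$ on $\widetilde\Sigma$. Choose $a\in\C$ with
$\Fr(a)\ne a$, and let $\NN'$ be the module $\NN[\partial_t^{-1}]$ with the action of $t$
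replaced by $t+a\hbar$. It is the additive convolution in $t$ of $\NN$ with the regular
holonomic module $\tau^{-a}\C[\tau^{\pm1}]$, so it is regular holonomic. We have
$$(t+a\hbar)^p=t^p+(a^p-a)\hbar^p\,\,.$$
So passing to $\NN'$ replaces $t$ by $t+bH$ and $\lambda$ by $\lambda+b\,dH/H$, for some
$b\ne0$. The function $t+bH$ is transcendental over $\C(x)$, and the previous argument applies
to $\NN'$. $\Box$

\section{Construction of the bimodule}\label{sec:proof}

Here we prove Theorem \ref{thm:exist} for an exact $\phi$. Embed $X$ and $Y$ in affine spaces,
and let $i:Z=X\times Y\subset\A^N$ be the product embedding. We denote the coordinates on $V$
by $(x,\xi,y,\eta)$ accordingly.

Let $L$ be the graph from Proposition \ref{prop:real}. By Lemma \ref{lmm:linear} we can apply
Proposition \ref{prop:supp} to $gL^\sharp$ for a general $g\in\Sp(V)$, and then transform back
by $g^{-1}$. This is compatible with supports modulo $p$ by \cite[Proposition 2]{BK}. We
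obtain an $A_N$-module $M^\sharp$, which does not depend on any infinite prime. Now fix
$\iota$. The support of $M^\sharp_\k$ is the reduction of $\Sigma_1$, where $\Sigma$ is a
logarithmic family and $\Sigma_0=L^\sharp$ with multiplicity one.

\subsection{The support is a graph}

First, $\Sigma$ lies over $Z$. Indeed, let $z_0\in\A^N$ be the image of a point of $\Sigma$.
Apply Lemma \ref{lmm:escape}(b) to the constant arc at this point and to the transformation
$a(s)(z,\zeta)=((z-z_0)/s,\,s\zeta)$. We see that $z_0$ is a limit of points of $Z$.

The general fiber of $\Sigma$ is Lagrangian, so it is invariant under the Hamiltonian flows
of the equations of $Z$. Hence $\Sigma$ is the preimage of a closed irreducible subvariety
$$\Sigma^Z\subset T^*X\times T^*Y\times\A^1\,\,.$$
Here we change the sign of covectors on $X$, so that $L$ becomes the usual graph of $\phi$.

\begin{lmm}\label{lmm:graph}
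There is $\beta\in\Olog(X)$ such that for every $H$ the fiber $\Sigma^Z_H$ is the graph of
$\phi\circ T_{H\beta}$, with multiplicity one.
\end{lmm}

{\bf Proof}: We claim that the projection $\Sigma^Z\to T^*X\times\A^1$ is proper. Otherwise
there is an arc in $\Sigma^Z$ which is bounded in $T^*X\times\A^1$ and unbounded in $T^*Y$.
Lift it to an arc $(x(s),\xi(s),y(s),\eta(s),H(s))$ in $\Sigma$ by means of splittings of the
conormal sequences of $X$ and $Y$. After a change of parameter, the pole of $\eta(s)$, if
there is one, has order $k\ge2$. Apply Lemma \ref{lmm:escape}(b) to
$$a(s)(x,\xi,y,\eta)=\big(x,\,\xi,\,(y-y(s))/s,\,s(\eta-\eta(s))\big)\,\,.$$
We obtain an arc $(x',\xi',y',\eta')$ in $L^\sharp$ such that $x',\xi'$ are bounded and
$$y'=y(s)+O(s),\qquad \eta'=\eta(s)+O(1/s)\,\,.$$
As $L$ is the graph of a regular map, $y'$ and the restriction of $\eta'$ to $T_{y'}Y$ are
bounded. So $y(s)$ and $y'$ have a common limit $y_0\in Y$, and $\eta(s)$ must have a pole.
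Then $s^k\eta(s)$ and $s^k\eta'$ have a common nonzero limit. This limit lies in the image of
the splitting and also vanishes on $T_{y_0}Y$, a contradiction.

So the projection is finite. It has degree one, as we see at $H=0$, and hence is an
isomorphism. Thus $\Sigma^Z$ is the graph of a regular map $\Phi:T^*X\times\A^1\to T^*Y$ with
$\Phi(\cdot,0)=\phi$, and on $\Sigma$ we have
$$\Phi^*\omega_Y=\omega_X+dH\wedge\lambda\,\,.$$
In particular $dH\wedge\lambda$ is regular, so the poles of $\lambda$ on $\Sigma$ lie in
fibers of $H$. The variety $\Sigma$ is an iterated affine bundle over $X\times\A^1$.
Logarithmic forms on an affine bundle come from the base, and those on a product are sums of
forms on the factors. Therefore $\lambda=\beta+c(H)\,dH$ with $\beta\in\Olog(X)$.

It follows that the map $(w,H)\mapsto\Phi(T_{-H\beta}w,H)$ pulls $\omega_Y$ back to $\omega_X$.
Such a map is a submersion whose differential kills $\partial/\partial H$. So it does not
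depend on $H$, and equals $\phi$. $\Box$

\subsection{Invertibility}

The variety $\Sigma_1$ is smooth, and is finite of degree $m$ over $\A^N$ under the linear
projection determined by $g$. Over the corresponding polynomial subalgebra of the center,
$M^\sharp_\k$ is locally free of rank $mp^N$. So it is a Cohen--Macaulay module of length $p^N$
at the generic point of its support. This is the least possible length of a nonzero module over an
Azumaya algebra of degree $p^N$. Hence the module is killed by the ideal of $\Sigma_{1,\k}$
generically, and therefore everywhere. We conclude that $M^\sharp_\k$ is a vector bundle of rank
$p^N$ on $\Sigma_{1,\k}$.

As in Lemma \ref{lmm:flat}(b), the module $M^\sharp$ is supported on $Z$. So it is the direct
image of a finitely generated $\D(Z)$-module $M$. Passing from left to right modules on $X$, which
accounts for the change of sign above, we regard $M$ as a $\D(Y)$-$\D(X)$-bimodule. In \'etale
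coordinates $M^\sharp_\k=M_\k\otimes\k[\partial_1,\dots,\partial_c]$, where $c$ is the
codimension of $Z$. Hence $M_\k$ is a vector bundle of rank $p^{\dim Z}$ on the graph of
$\phi\circ T_\beta$. In other words, it splits the restriction of the Azumaya algebra
$\D(Y)_\k\otimes\D(X)_\k^{op}$ to this graph. So $M_\k$ is an invertible bimodule which induces
$\phi\circ T_\beta$ on the centers.

It remains to see that $M$ itself is invertible. Give weight $1$ to the generators $y_j$ of
$\D(Y)$ from the proof of Proposition \ref{prop:symbol}, and a large weight to the $v_j$. We get
a filtration of $\D(Y)$ whose graded algebra is commutative and finitely generated. Give
weight $0$ to all of $\D(X)$, and filter $M$ accordingly, starting from a finite set of
generators. Then $\gr M$ is finitely generated over $\gr\D(Y)\otimes\D(X)^{op}$, so we may
assume that it is free over $R$. In this case it commutes with reduction. Fix one $\k$ for
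which $M_\k$ is invertible. Then $M_\k$ is finitely generated over $\D(X)_\k$, so
$\gr_jM_\k=0$ for large $j$. A projective module over a domain which has a zero fiber is zero,
so $\gr_jM=0$ for large $j$. Thus $M$ is finitely generated over $\D(X)$, and by symmetry over
$\D(Y)$.

The modules $\Ext^j_{\D(X)}(M,\D(X))$ are computed by a finite resolution of $M$ by finitely generated
projective modules. By generic freeness they commute with reduction, so they vanish for $j>0$. Hence $M$
is projective over $\D(X)$, and it is a generator because $\D(X)$ is simple. The map
$\D(Y)\to\End_{\D(X)}M$ is injective because $\D(Y)$ is simple. Its target embeds in a
finite sum of copies of $M$, so its cokernel is a finitely generated $\D(Y)$-module. The
cokernel has zero reductions, so it is zero. Thus $M\in\Mor(X,Y)$ and
$\phi_{M,\iota}=\phi\circ T_\beta$. This completes the proof of Theorem \ref{thm:exist}, and
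with it of Theorems \ref{thm:iff} and \ref{thm:main}. $\Box$

\section{On the case of the affine space, and on further extensions}

If $T^*X$ is isomorphic to an affine space, then $X$ is contractible and hence spin. So Proposition
\ref{prop:symbol} and Theorem \ref{thm:exist} give the following, with no spin assumption.

\begin{cor}
For a smooth connected affine variety $X$, the algebra $\D(X)$ is Morita equivalent to $A_n$ if and only
if $T^*X$ is symplectomorphic to the standard space $\A^{2n}$.
\end{cor}

Suppose that $\Olog(X)=0$ in Theorem \ref{thm:exist}. Then the conclusion can be stated
without ultrafilters: for a suitable model over $R$, every reduction of $M$ induces the
reduction of $\phi$ on the centers. Otherwise the closed points where this fails would be dense
in the spectrum of $R$. An ultrafilter on this set would then embed $R$ in an ultraproduct, and
the embedding would extend to an infinite prime with $\phi_{M,\iota}\ne\phi$.

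Following \cite{KF}, we say that a Lagrangian subvariety $L\subset\A^{2n}$ {\it lifts} if some
holonomic $A_n$-module has a model all of whose reductions are supported on $L$ with
multiplicity one. Linear Lagrangian subspaces lift. Tensoring with the bimodules constructed above we
obtain the next statement.

\begin{cor}
The class of Lagrangian subvarieties of $\A^{2n}$ which lift is invariant under all polynomial
symplectomorphisms. In particular, the Lagrangian subvarieties $L_n\simeq\A^n$, $n\ge2$, shown
in \cite{KF} not to lift, cannot be made linear by a polynomial symplectomorphism.
\end{cor}

Two questions are left open here. First, we have not shown that our bimodules can be chosen
free of rank one. So we make no claim about isomorphisms of algebras, and in particular about
Conjecture 1 of \cite{BK}. Second, for varieties which are not spin, Theorem \ref{thm:exist}
covers only the symplectomorphisms preserving $w_2$. We expect Theorem \ref{thm:main} to hold
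for all smooth affine varieties if $\D(X)$ is replaced by the algebra of differential
operators on half-forms.

\end{document}
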